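\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator*{\av}{avg}

\begin{document}
\title{Stable harmonic maps into quarter-pinched spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the harmonic map version of the Lawson-Simons conjecture. For $n\geq 3$ and any $\delta<1/(n-1)$ we construct a strictly $\delta$-pinched metric on $\Sph^n$ which receives nonconstant stable harmonic maps from closed Riemann surfaces. In dimensions $3$ and $4$ this includes strictly $1/4$-pinched metrics, and in dimension $3$ such a metric receives stable maps from surfaces of every genus at least $4$. The pinching is global and the maps are local minimizers of energy. The metrics may be taken $C^1$ close to the round metric, and among such metrics the constant $1/(n-1)$ is sharp.
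\end{abstract}

\maketitle

\section{Introduction}

Positive curvature works against stability, and the round sphere is the model case. By summing the second variation over the gradients of the coordinate functions, Lawson and Simons \cite{LS} showed that $\Sph^n$ contains no closed stable minimal submanifold. Leung \cite{Le} showed in the same way that for $n\geq 3$ a stable harmonic map from a closed manifold to $\Sph^n$ is constant. Here a harmonic map is {\it stable} if the second variation of the energy $E(u)=\frac12\int|du|^2$ is nonnegative.

We call a closed manifold {\it strictly $\delta$-pinched} if its sectional curvature satisfies $\min K>\delta\max K>0$, where the extrema are taken over all two-planes at all points. Lawson and Simons conjectured that their theorem holds in every simply connected strictly $1/4$-pinched manifold; see \cite{FT} for the history. The corresponding statement for the energy is known as the harmonic version of their conjecture (see \cite{Ho}, \cite{O}, and the recent account in \cite{HaW}).

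\begin{conjecture}
If $M^n$, $n\geq 3$, is closed, simply connected and strictly $1/4$-pinched, then every stable harmonic map from a closed Riemannian manifold to $M$ is constant.
\end{conjecture}

Howard \cite{Ho} proved this with $1/4$ replaced by a constant $\delta(n)<1$, and Okayasu \cite{O} proved it with the constant $0.83$ in all dimensions. Howard and Wei \cite{HoW} obtained the conclusion for a class of submanifolds of Euclidean space.

The best evidence for the constant $1/4$ comes from surfaces. The work of Aminov \cite{Am} and Micallef-Moore \cite{MM} shows that under this pinching nonconstant harmonic two-spheres are unstable. The argument of \cite{MM} uses holomorphic sections of the complexified pullback bundle, and in positive genus these need not exist. Fraser \cite{F} and Fraser-Schoen \cite{FS} overcame this for minimal tori by passing to coverings. Very recently Li and Wang \cite{LW} showed that a closed oriented minimal surface of any genus in a manifold of positive isotropic curvature becomes unstable on some finite covering. These results leave open whether, in a pinched sphere, one can dispense with the covering. We show that for harmonic maps one cannot. Let $g_0$ denote the metric of the unit sphere.

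\begin{theorem}\label{main}
Let $n\geq 3$ and $0<\delta<1/(n-1)$. There is a smooth strictly $\delta$-pinched metric $g$ on $\Sph^n$ such that, for every sufficiently large genus, some closed Riemann surface of that genus admits a nonconstant smooth stable harmonic map to $(\Sph^n,g)$. The metric may be chosen arbitrarily close to $g_0$ in the $C^1$ topology.
\end{theorem}

The maps are more than stable: each minimizes energy among all $W^{1,2}$ maps which are sufficiently close to it in $L^2$. Taking products in the domain we obtain the following.

\begin{corollary}\label{false}
The conjecture is false for $n=3$ and $n=4$, with domains of every dimension at least $2$. It remains false if $1/4$ is replaced by any constant less than $1/2$ when $n=3$, or less than $1/3$ when $n=4$.
\end{corollary}

In dimension $3$ there is an explicit example of small genus.

\begin{theorem}\label{genus}
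There is a strictly $1/4$-pinched metric on $\Sph^3$ which receives a nonconstant stable harmonic map from a closed Riemann surface of each genus at least $4$.
\end{theorem}

The constant in Theorem \ref{main} is the exact threshold near the round metric.

\begin{theorem}\label{sharp}
Let $n\geq 3$ and $\delta>1/(n-1)$. If $g$ is a strictly $\delta$-pinched metric on $\Sph^n$ which is sufficiently close to $g_0$ in the $C^1$ topology, then every stable harmonic map from a closed manifold to $(\Sph^n,g)$ is constant.
\end{theorem}

The idea of the construction can be seen in Leung's proof. For a unit vector $X$ in the image of $du$, his sum has a positive term $1$, from stretching in the direction $X$, and a negative term $-\mathrm{Ric}(X,X)$. The first depends only on the connection. The second can be changed along a curve without changing the connection there, and we can bring it close to $-(n-1)\delta$ while keeping the metric $\delta$-pinched. The sum is then positive if $\delta<1/(n-1)$. This is of no use for a single closed geodesic, whose normal variations do not feel the stretching term. It is of use for a graph, because at a vertex a variation normal to one edge stretches the others. In Section \ref{section:nets} we find harmonic maps from weighted graphs for which this coupling controls every variation. In Section \ref{section:metric} we lower the curvature along them, and in Section \ref{section:surfaces} we replace the graphs by surfaces with long necks. Theorem \ref{sharp} is proved in Section \ref{section:sharp}.

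Several of the ingredients have precedents. The change of metric is an explicit instance of Gromov's local flexibility principle, as developed by B\"ar and Hanke \cite{BH}. The passage from graphs to surfaces follows the method of Kohn and Sternberg \cite{KS} for producing local minimizers from a limiting problem. Geodesic necks of harmonic maps from degenerating surfaces were studied by Chen and Tian \cite{CT}, and their contribution to the index by Da Lio, Rivi\`ere and Schlagenhauf \cite{DRS}. Geodesic nets which are stable for length were constructed in convex hypersurfaces by Cheng \cite{C}.

We do not settle the conjecture of Lawson and Simons on minimal submanifolds. Our maps are close to maps of graphs, and we make no claim about conformal maps or about stability for area. We also do not decide the harmonic version for $n\geq 5$.

\section{Stable nets in the round sphere}\label{section:nets}

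Let $G$ be a finite connected graph with a weight $w_e>0$ on each edge $e$, and identify each edge with $[0,1]$. If $M$ is a closed Riemannian manifold, $W^{1,2}(G,M)$ denotes the space of continuous maps $\gamma$ whose restrictions $\gamma_e$ to the edges are in $W^{1,2}$. The energy of $\gamma$ is
\[
\cE(\gamma)=\frac12\sum_e w_e\int_0^1|\gamma_e'|^2\,ds.
\]
The map $\gamma$ is a critical point if and only if each $\gamma_e$ is a geodesic and $\gamma$ is {\it balanced}; that is, at each vertex the outgoing velocities, multiplied by the weights, add up to zero. The second variation at a critical point is
\begin{equation}\label{second}
I(V)=\sum_e w_e\int_0^1\left(|D_sV|^2-R(V,\gamma_e',V,\gamma_e')\right)ds,
\end{equation}
where $V$ is a $W^{1,2}$ vector field along $\gamma$ which is continuous at the vertices. Our sign convention is $R(X,Y,X,Y)=K|X\wedge Y|^2$.

\begin{definition}
A {\it net} is a critical point $\gamma:G\to(\Sph^n,g_0)$ of $\cE$ whose edges have lengths $\ell_e\in(0,\pi)$. For $0<m<1$ the net is {\it $m$-stable} if
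\[
I_m(V)=\sum_e w_e\int_0^1\left(|D_sV|^2-m\ell_e^2|V^\perp|^2\right)ds>0
\]
for all $V\neq0$, where $V^\perp$ is the component of $V$ normal to the edge.
\end{definition}

Thus $I_m$ is the second variation we would have if the connection were round but the curvature along the edges were $m$. Its positivity is a finite dimensional question. Consider an edge of length $\ell$ from $x$ to $y$, with unit tangent $T$, and write
\[
V_x=aT_x+A,\qquad V_y=bT_y+B,
\]
where $A,B\in\R^{n+1}$ are orthogonal to the plane spanned by $x$ and $y$. With $\theta=\sqrt m\,\ell$ we set
\begin{equation}\label{edge}
q_e(V)=(a-b)^2+\frac{\theta}{\sin\theta}\left((|A|^2+|B|^2)\cos\theta-2\ip AB\right).
\end{equation}

\begin{lemma}\label{vertex}
If $\sum_e w_eq_e$ is a positive definite function of the values of $V$ at the vertices, then the net is $m$-stable.
\end{lemma}

\begin{proof}
Constant vectors orthogonal to $x$ and $y$ are parallel along the edge, and so is $T$. The tangential part of $V$ therefore contributes at least $(a-b)^2$ to the integral over the edge. The normal part is a function $Z$ with $Z(0)=A$ and $Z(1)=B$, and it contributes $\int_0^1(|Z'|^2-\theta^2|Z|^2)\,ds$. Since $\theta<\pi$, this is minimized by the solution of $Z''+\theta^2Z=0$, and the minimum is the second term in \eqref{edge}. Hence $I_m(V)\geq\sum_e w_eq_e(V)$, which is positive unless $V$ vanishes at all vertices. In that case $I_m(V)>0$ for $V\neq0$, again because $\theta<\pi$.
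\end{proof}

\subsection{A net with nine edges}

We regard $\Sph^3$ as the unit sphere of $\mathbb C\times\mathbb C$. Let $x_1,x_2,x_3$ be the cube roots of unity in $\mathbb C\times\{0\}$, and let $y_1,y_2,y_3$ be those in $\{0\}\times\mathbb C$. Join each $x_j$ to each $y_k$ by the arc of length $\pi/2$, with weight $1$. The outgoing unit tangents at $x_j$ are the $y_k$, and those at $y_k$ are the $x_j$, so the map is balanced. The graph has $6$ vertices and $9$ edges, and its first Betti number is $4$.

\begin{proposition}\label{nine}
This net is $m$-stable for some $m>1/4$.
\end{proposition}

\begin{proof}
Write
\[
V_{x_j}=f_j\,ix_j+U_j,\qquad V_{y_k}=h_k\,iy_k+W_k,
\]
with $f_j,h_k\in\R$, $U_j\in\{0\}\times\mathbb C$ and $W_k\in\mathbb C\times\{0\}$. On the edge from $x_j$ to $y_k$ we use the normal basis $ix_j,iy_k$, and we have
\[
a-b=\ip{U_j}{y_k}+\ip{W_k}{x_j},\quad A=(f_j,\ip{U_j}{iy_k}),\quad B=(\ip{W_k}{ix_j},h_k).
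\]
Let $\bar U$ and $\bar W$ be the means of the $U_j$ and of the $W_k$. We average \eqref{edge} over the nine edges, using that the mean of $\ip{W}{x_j}^2$, or of $\ip{W}{ix_j}^2$, is $\frac12|W|^2$ for $W\in\mathbb C\times\{0\}$, and similarly for the $y_k$.

The mean of $a-b$ over $j$ is $\ip{\bar U}{y_k}$, its mean over $k$ is $\ip{\bar W}{x_j}$, and its mean over both is zero. By Bessel's inequality,
\[
\av_{j,k}\,(a-b)^2\geq\tfrac12\left(|\bar U|^2+|\bar W|^2\right).
\]
We have $\theta=\sqrt m\,\pi/2<\pi/2$. Completing the square, we find that the first components of $A$ and $B$ contribute
\[
\theta\cot\theta\left[\av_j\Big(f_j-\frac{\ip{\bar W}{ix_j}}{\cos\theta}\Big)^2+\frac12\av_k|W_k-\bar W|^2\right]-\frac12\,\theta\tan\theta\,|\bar W|^2
\]
to the average. The second components contribute the same expression with $f,W,x$ replaced by $h,U,y$. The total is therefore positive definite if $\theta\tan\theta<1$. When $m=1/4$ we have $\theta\tan\theta=\pi/4<1$, so this also holds for $m$ slightly larger than $1/4$. The result follows from Lemma \ref{vertex}.
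\end{proof}

\subsection{Nets with short edges}

To reach the constant $1/(n-1)$ we use nets in which most of the weight is carried by short edges pointing in all directions. We choose the weights so that both the balancing condition and the second variation reduce to integrals of polynomials.

Let $\sigma$ be the rotation invariant probability measure on $\Sph^n$, and put
\[
p_N(t)=\Big(\frac{1+t}{2}\Big)^N,\qquad c_N=\int p_N(\ip xy)\,d\sigma(y).
\]
The distribution of $s=(1+\ip xy)/2$ is a multiple of $(s(1-s))^{n/2-1}ds$. It follows that $c_{N+1}/c_N=(N+n/2)/(N+n)$, and hence, writing $t=\ip xy$,
\begin{equation}\label{moment}
\int p_N(t)(1-t)\,d\sigma(y)=2(c_N-c_{N+1})=\frac{n\,c_{N+1}}{N+n/2}.
\end{equation}
By the Funk-Hecke formula, the integral operator with kernel $p_k(\ip xy)$ acts on spherical harmonics of degree $j$ by a scalar $\lambda_j$, with $\lambda_0=c_k$ and $\lambda_j=0$ for $j>k$. For $j\leq k$, Rodrigues' formula and $j$ integrations by parts (see \cite{Mu}) show that $\lambda_j$ is a positive multiple, independent of $j$, of
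\[
\frac{k!}{(k-j)!\,\Gamma(j+n/2)}\int_0^1 s^{k+n/2-1}(1-s)^{j+n/2-1}ds=\frac{k!\,\Gamma(k+n/2)}{(k-j)!\,\Gamma(k+j+n)}.
\]
Thus $\lambda_0>\lambda_1>\dots>\lambda_k>0$, and for $k\geq2$
\begin{equation}\label{gaps}
\lambda_0-\lambda_1=\frac{n\,c_k}{k+n},\qquad
\frac{\lambda_0-\lambda_2}{n+1}=\frac{(2k+n)\,c_k}{(k+n)(k+n+1)}.
\end{equation}

\begin{proposition}\label{dense}
If $n\geq3$ and $0<m<1/(n-1)$, there is an $m$-stable net in $\Sph^n$.
\end{proposition}

\begin{proof}
Fix a large integer $N$ and let $k=N+1$. Choose a finite set $P\subset\Sph^n$ and numbers $\omega_x>0$ for $x\in P$ such that
\begin{equation}\label{cubature}
\sum_{x\in P}\omega_x\varphi(x)=\int\varphi\,d\sigma
\end{equation}
for every polynomial $\varphi$ of degree at most $2k$. These exist by Carath\'eodory's theorem, since the integral of the vector of all monomials of degree at most $2k$ lies in the convex hull of its values.

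Join each pair of points $x,y\in P$ with $y\neq\pm x$ by the minimizing arc. If $\ell$ is its length and $t=\cos\ell=\ip xy$, we give it the weight
\[
w_{xy}=\omega_x\omega_y\,p_N(t)\,\frac{\sin\ell}{\ell}.
\]
The graph is connected, since $P$ spans $\R^{n+1}$. The velocity of the arc at $x$ is $(\ell/\sin\ell)(y-tx)$. The weighted sum of these velocities is
\[
\omega_x\sum_{y\in P}\omega_y\,p_N(t)(y-tx)=\omega_x\int p_N(t)(y-tx)\,d\sigma(y)=0,
\]
so we have a net. Here and below the terms with $y=\pm x$ vanish and may be included in the sums. We regard the values of $V$ at the vertices as a function $P\to\R^{n+1}$, with the norm $\|V\|^2=\sum\omega_x|V_x|^2$. We estimate $\sum w_eq_e$ in three steps.

\medskip
\noindent\underline{\em Step 1.} {\it A single edge.}
Since $\ip{T_x}{T_y}=t$, we have
\[
|V_x-V_y|^2=(a-b)^2+2(1-t)ab+|A-B|^2.
\]
The second term in \eqref{edge} equals
\[
\frac{\theta}{\sin\theta}|A-B|^2-\theta\tan\frac\theta2\,(|A|^2+|B|^2).
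\]
Now $\theta/\sin\theta\geq1$, and $\theta\tan(\theta/2)\leq m\ell\tan(\ell/2)$ by convexity of the tangent. Therefore
\[
q_e\geq|V_x-V_y|^2-(1-t)(a^2+b^2)-m\ell\tan\frac\ell2\,(|A|^2+|B|^2).
\]
We multiply by $w_{xy}$ and use
\[
\frac{1+t}{2}\leq\frac{\sin\ell}{\ell}\leq1,\qquad \sin\ell\,\tan\frac\ell2=1-t.
\]
Summing over the edges we obtain $\sum_e w_eq_e\geq S_1-S_2$, where
\begin{align*}
S_1&=\frac12\sum_{x,y\in P}\omega_x\omega_y\,p_k(t)\,|V_x-V_y|^2,\\
S_2&=\sum_{x,y\in P}\omega_x\omega_y\,p_N(t)(1-t)\left(a^2+m|A|^2\right).
\end{align*}
In $S_2$ the quantities $a$ and $A$ are the components of $V_x$ for the edge from $x$ to $y$.

\medskip
\noindent\underline{\em Step 2.} {\it The sum $S_2$.}
We have $a^2+m|A|^2=m|V_x|^2+(1-m)a^2$ and $a=\ip{V_x}{y}/\sin\ell$. Hence
\[
p_N(t)(1-t)\,a^2=\tfrac12\,p_{N-1}(t)\ip{V_x}{y}^2,
\]
which is a polynomial in $y$ of degree $k$. By \eqref{cubature} we may replace the sum over $y$ by the integral. For fixed $t$ the mean of $a^2$ is $|V_x|^2/n$, so \eqref{moment} gives
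\begin{equation}\label{S2}
S_2=\frac{1+(n-1)m}{N+n/2}\,c_k\|V\|^2.
\end{equation}

\medskip
\noindent\underline{\em Step 3.} {\it The sum $S_1$.}
By \eqref{cubature}, restriction to $P$ preserves the $L^2$ inner product of polynomials of degree at most $k$. For $j\leq k$ let $\Pi_j$ be the orthogonal projection of functions on $P$ onto the restrictions of the spherical harmonics of degree $j$. Expanding $p_k(\ip xy)$ in spherical harmonics shows that the operator on $P$ with this kernel is $\sum_j\lambda_j\Pi_j$. Applying the projections to each component of $V$, we get
\begin{align*}
S_1&=\lambda_0\|V\|^2-\sum_{j=0}^k\lambda_j\|\Pi_jV\|^2\\
&\geq(\lambda_0-\lambda_1)\|\Pi_1V\|^2+(\lambda_0-\lambda_2)\left(\|V-\Pi_1V\|^2-\|\Pi_0V\|^2\right).
\end{align*}
We now use the fact that $V$ is tangent to the sphere. Let $v=\Pi_0V\in\R^{n+1}$ and $v^\top(x)=v-\ip vx x$. The components of $v^\top$ are sums of harmonics of degrees $0$ and $2$, and $\|v^\top\|^2=\frac n{n+1}|v|^2$. Therefore
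\[
|v|^2=\sum_x\omega_x\ip{V_x}{v^\top(x)}=\sum_x\omega_x\ip{V_x-\Pi_1V(x)}{v^\top(x)},
\]
and so $|v|^2\leq\frac n{n+1}\|V-\Pi_1V\|^2$. The second quantity in \eqref{gaps} is smaller than the first, and we conclude that
\begin{equation}\label{S1}
S_1\geq\frac{\lambda_0-\lambda_2}{n+1}\,\|V\|^2=\frac{2k+n}{(k+n)(k+n+1)}\,c_k\|V\|^2.
\end{equation}

\medskip
Combining \eqref{S2} and \eqref{S1}, we have
\[
\sum_e w_eq_e\geq\frac{c_k}{N}\left(1-(n-1)m+O(N^{-1})\right)\|V\|^2,
\]
where the error depends only on $n$. For large $N$ this is positive definite, and Lemma \ref{vertex} completes the proof.
\end{proof}

\section{Lowering the curvature along a net}\label{section:metric}

We now turn $I_m$ into a true second variation, up to a small error. The edges of a net may cross or overlap, so we work with the great circles which contain them.

\begin{lemma}\label{lower}
Let $C_1,\ldots,C_l$ be distinct great circles in $\Sph^n$, $n\geq3$, and let $0<m<1$ and $\epsilon>0$. There are a smooth metric $g$ on $\Sph^n$ and smooth functions $\chi_i:C_i\to[0,1]$, each equal to $1$ outside a set of length less than $\epsilon$, such that:
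\begin{enumerate}
\item[(i)] $\|g-g_0\|_{C^1}<\epsilon$, and all sectional curvatures of $g$ lie in $[m-\epsilon,1+\epsilon]$;
\item[(ii)] $g$ and $g_0$ agree to first order at every point of every $C_i$;
\item[(iii)] if $T$ is the unit tangent of $C_i$ and $X\perp T$, then
\[
R(X,T,X,T)=\left(1-(1-m)\chi_i\right)|X|^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The circles meet in finitely many points. Choose $\chi_i$ to vanish near these points and to equal $1$ outside a set of length less than $\epsilon$. Then the support of $\chi_i$ has positive distance from the other circles.

Fix $C=C_i$ and $\chi=\chi_i$. The tube of small radius $r_0$ about $C$ is a product $D\times C$ with the metric
\[
g_0=g_D+\cos^2r\,d\tau^2.
\]
Here $(D,g_D)$ is a ball of radius $r_0$ in $\Sph^{n-1}$, $r$ is the distance from its center, and $\tau$ is arclength on $C$. Let $\zeta:\R\to[0,1]$ be a smooth function which is $0$ on $(-\infty,3/2]$ and $1$ on $[2,\infty)$, and put
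\[
\beta(r)=\zeta\Big(\frac{\log r}{\log r_0}\Big),\qquad \eta=\frac1{|\log r_0|}.
\]
Then $\beta=1$ for $r\leq r_0^2$, $\beta=0$ for $r\geq r_0^{3/2}$, and $|r\beta'|+|r^2\beta''|=O(\eta)$. We define
\[
g=g_D+h^2d\tau^2,\qquad h=\cos r+\chi(\tau)\psi(r),\qquad \psi=\tfrac12(1-m)\,r^2\beta(r).
\]
This is a smooth metric which equals $g_0$ near the boundary of the tube. For small $r_0$ the modifications made along different circles have disjoint supports, and the one made along $C_i$ vanishes near $C_j$ for $j\neq i$. The difference $g-g_0$ is $O(r^2)$ and its first derivatives are $O(r)$. This gives (ii), and also the first part of (i) when $r_0$ is small.

To compute the curvature, let $T=h^{-1}\partial_\tau$ and let $X,Y,Z$ be tangent to $D$. The slices $\tau=\text{const}$ are totally geodesic and have curvature $1$, so $R(X,Y,Z,T)=0$ by the Codazzi equation. We have $\nabla_XT=0$, $\nabla_TT=-h^{-1}\nabla^Dh$ and $[X,T]=-h^{-1}(Xh)T$, which give
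\begin{equation}\label{mixed}
R(X,T,X,T)=-h^{-1}\Hess_Dh(X,X).
\end{equation}
Note that no derivatives in $\tau$ appear. Every two-plane has an orthonormal basis $X,\ \cos\alpha\,Y+\sin\alpha\,T$, with $X,Y$ orthonormal and tangent to $D$. Its curvature is
\begin{equation}\label{plane}
\cos^2\alpha+\sin^2\alpha\;R(X,T,X,T).
\end{equation}

We have $\Hess_D\cos r=-\cos r\,g_D$. The eigenvalues of $\Hess_D\psi$ are
\[
\psi''=(1-m)\left(\beta+2r\beta'+\tfrac12r^2\beta''\right),\qquad
\psi'\cot r=(1-m)\left(\beta+\tfrac12r\beta'\right)r\cot r,
\]
and both are $(1-m)\beta+O(\eta)$. Since $h=1+O(r_0^2)$, it follows from \eqref{mixed} that for unit $X$
\[
R(X,T,X,T)=1-(1-m)\chi\beta+O(\eta).
\]
Together with \eqref{plane} this proves (i) for small $r_0$. At $r=0$ we have exactly $h=1$ and $\Hess_D\psi=(1-m)g_D$, which gives (iii).
\end{proof}

\begin{proposition}\label{stablegraph}
Let $\gamma:G\to\Sph^n$, $n\geq3$, be an $m$-stable net, and let $0<\delta<m$. There is a strictly $\delta$-pinched metric $g$, as close as we wish to $g_0$ in $C^1$, for which $\gamma$ is a critical point of $\cE$ and the second variation satisfies $I(V)\geq c\|V\|_{W^{1,2}}^2$ for some $c>0$.
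\end{proposition}

\begin{proof}
The form $I_m$ is positive definite, and it differs from the square of a norm on $W^{1,2}$ by a term which is continuous in $L^2$. By Rellich's theorem, $I_m(V)\geq 2c\|V\|_{W^{1,2}}^2$ for some $c>0$.

Apply Lemma \ref{lower} to the great circles containing the edges. If $\epsilon$ is small then $m-\epsilon>\delta(1+\epsilon)$, so $g$ is strictly $\delta$-pinched. By (ii) the metric and the connection along $\gamma$ are unchanged, and so $\gamma$ is still critical. By (iii) and \eqref{second},
\[
I(V)=I_m(V)-(1-m)\sum_e w_e\ell_e^2\int_0^1(1-\chi)\,|V^\perp|^2\,ds,
\]
where $\chi$ denotes the function $\chi_i$ of the circle containing the edge. On the edge $e$ the integrand is supported in a set of measure at most $\epsilon/\ell_e$. Since $\sup|V|$ is controlled by the $W^{1,2}$ norm, the last term is at most $C\epsilon\|V\|_{W^{1,2}}^2$ in absolute value. The constants $c$ and $C$ depend only on the net and on $m$, so we may take $C\epsilon\leq c$.
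\end{proof}

\section{Stable harmonic maps from surfaces with long necks}\label{section:surfaces}

In this section $M$ is any closed Riemannian manifold. We embed it isometrically in a Euclidean space, and we use this embedding to define $L^2$ distances and Sobolev spaces of maps.

\begin{proposition}\label{necks}
Let $\gamma:G\to M$ be a nonconstant critical point of $\cE$ with $I(V)\geq c\|V\|^2_{W^{1,2}}$ for some $c>0$. For every integer $p\geq b_1(G)$ there are a closed Riemann surface $\Sigma$ of genus $p$ and a nonconstant smooth harmonic map $u:\Sigma\to M$ which minimizes energy among all $W^{1,2}$ maps sufficiently close to it in $L^2$. In particular $u$ is stable.
\end{proposition}

\begin{proof}
\underline{\em Step 1.} {\it There is $\rho>0$ such that $\cE(v)>\cE(\gamma)$ for all $v\in W^{1,2}(G,M)$ with $0<\|v-\gamma\|_{L^2}\leq\rho$.}

Since $G$ is one dimensional, $\cE$ is a smooth function on the Hilbert manifold $W^{1,2}(G,M)$. By hypothesis $\gamma$ is a strict local minimum in the $W^{1,2}$ topology. If the claim failed, there would be maps $v_i\neq\gamma$ converging to $\gamma$ in $L^2$ with $\cE(v_i)\leq\cE(\gamma)$. They converge weakly in $W^{1,2}$, and lower semicontinuity gives $\cE(v_i)\to\cE(\gamma)$. The convergence is therefore strong, which is a contradiction.

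\medskip
\noindent\underline{\em Step 2.} {\it The surfaces.}

For each vertex $x$, take a connected closed Riemann surface and remove from it one coordinate disk for each end of an edge at $x$. Call the result $S_x$. We choose the genera of the $S_x$ to add up to $p-b_1(G)$. For $L>0$ and each edge $e$, join the two corresponding boundary circles by the flat cylinder $[0,L/w_e]\times\R/\mathbb Z$, compatibly with the orientations. This produces a closed Riemann surface $\Sigma_L$ of genus $p$.

We rescale the first coordinate and identify each cylinder with $Z_e=[0,1]\times\R/\mathbb Z$, with coordinates $(s,\phi)$. For $u\in W^{1,2}(\Sigma_L,M)$ we then have
\begin{equation}\label{scaled}
L\,E(u)=\frac12\sum_e\int_{Z_e}\Big(w_e|u_s|^2+\frac{L^2}{w_e}|u_\phi|^2\Big)ds\,d\phi+L\sum_xE(u|_{S_x}).
\end{equation}
Define
\[
d(u)^2=\sum_e\int_{Z_e}|u(s,\phi)-\gamma_e(s)|^2\,ds\,d\phi.
\]
The map which equals $\gamma_e(s)$ on $Z_e$ and $\gamma(x)$ on $S_x$ is Lipschitz. It has $d=0$ and energy $\cE(\gamma)/L$. The set $\{u\in W^{1,2}(\Sigma_L,M):d(u)\leq\rho\}$ is closed under weak convergence, so the energy attains its minimum on this set at some map $u_L$, and
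\begin{equation}\label{upper}
L\,E(u_L)\leq\cE(\gamma).
\end{equation}

\medskip
\noindent\underline{\em Step 3.} {\it We have $d(u_L)\to0$ as $L\to\infty$.}

Consider any sequence $L\to\infty$. By \eqref{scaled} and \eqref{upper}, the maps $u_L$ are bounded in $W^{1,2}(Z_e)$, their $\phi$ derivatives tend to zero in $L^2(Z_e)$, and $E(u_L|_{S_x})\to0$. After passing to a subsequence, $u_L$ converges weakly in $W^{1,2}(Z_e)$ and strongly in $L^2(Z_e)$ to a map $v_e(s)$ with values in $M$. By the Poincar\'e inequality we may also assume that $u_L$ converges in $W^{1,2}(S_x)$ to a constant $v_x$.

The traces of $u_L$ from the two sides of each boundary circle agree, and traces are weakly continuous. Hence $v_e$ takes the value $v_x$ at an end lying at $x$, and the $v_e$ define a map $v\in W^{1,2}(G,M)$. We have $\|v-\gamma\|_{L^2}=\lim d(u_L)\leq\rho$. By lower semicontinuity, \eqref{scaled} and \eqref{upper} give $\cE(v)\leq\cE(\gamma)$. Step 1 now implies $v=\gamma$, which proves the claim.

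\medskip
\noindent\underline{\em Step 4.} {\it Conclusion.}

Since $\gamma$ is nonconstant, $d$ has a positive lower bound on constant maps, independent of $L$. Fix $L$ so large that $d(u_L)$ is smaller than this bound and smaller than $\rho$. Then $u_L$ is nonconstant. Every map sufficiently close to $u_L$ in $L^2$ satisfies $d\leq\rho$, and so has energy at least $E(u_L)$.

As $M$ is bounded, this applies to every $W^{1,2}$ map which agrees with $u_L$ outside a sufficiently small disk. Thus $u_L$ is energy minimizing on small disks. By the theorem of Morrey \cite{Mo}, such a map from a surface to a closed manifold is smooth and harmonic. Finally, $t=0$ is a local minimum of $E(u_t)$ for every smooth variation $u_t$ of $u_L$, so $u_L$ is stable.
\end{proof}

We can now prove the existence theorems.

\begin{proof}[Proof of Theorems \ref{main} and \ref{genus}]
For Theorem \ref{main}, choose $m$ with $\delta<m<1/(n-1)$ and take the $m$-stable net given by Proposition \ref{dense}. Proposition \ref{stablegraph} provides a strictly $\delta$-pinched metric $g$, arbitrarily $C^1$ close to $g_0$, for which Proposition \ref{necks} applies to this net. We obtain the required maps in every genus $p\geq b_1(G)$.

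For Theorem \ref{genus} we argue in the same way with $\delta=1/4$ and the net of Proposition \ref{nine}, for which $b_1(G)=4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{false}]
We have $1/4<1/(n-1)$ for $n=3,4$, so Theorem \ref{main} gives the assertions for two dimensional domains. Let $u:\Sigma\to(\Sph^n,g)$ be one of these maps and let $Y$ be any closed Riemannian manifold. The composition of $u$ with the projection $\Sigma\times Y\to\Sigma$ is harmonic. Its second variation in a direction $V$ is the integral over $y\in Y$ of the second variation of $u$ in the direction $V(\cdot,y)$, plus the square of the $L^2$ norm of the derivative of $V$ along $Y$. It is therefore stable.
\end{proof}

\section{Metrics close to the round metric}\label{section:sharp}

It remains to show that the constant $1/(n-1)$ cannot be improved near $g_0$. This follows from the averaging argument of \cite{LS} and \cite{Le}.

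\begin{proof}[Proof of Theorem \ref{sharp}]
We write $o(1)$ for quantities which tend to zero with $\|g-g_0\|_{C^1}$. The scalar curvature is affine in the second derivatives of the metric, with coefficients which depend only on the metric. An integration by parts therefore shows that the total scalar curvature is continuous in the $C^1$ topology. It follows that $\max K\geq1-o(1)$, and so $\min K\geq\delta-o(1)$.

Let $V_0,\ldots,V_n$ be the $g_0$ gradients of the coordinate functions $x_0,\ldots,x_n$. For the round metric we have $\nabla_XV_a=-x_aX$, and
\[
\sum_a|\nabla_XV_a|^2=|X|^2,\qquad\sum_a|V_a\wedge X|^2=(n-1)|X|^2.
\]
These expressions involve only the metric and its first derivatives. For the metric $g$ we therefore have
\[
\sum_a\left(|\nabla_XV_a|^2-R(V_a,X,V_a,X)\right)\leq\left(1-(n-1)\delta+o(1)\right)|X|^2.
\]
If $u$ is a harmonic map from a closed manifold to $(\Sph^n,g)$, then the sum of the second variations in the directions $V_a\circ u$ is at most
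\[
\left(1-(n-1)\delta+o(1)\right)\int|du|^2.
\]
When $g$ is close to $g_0$ the coefficient is negative, and so a stable $u$ must be constant.
\end{proof}

\begin{remark}
Theorem \ref{sharp} shows that a counterexample in dimension $n\geq6$ could not be found among metrics arbitrarily $C^1$ close to the round one, and that $n=5$ is the borderline case. In dimension $3$ the optimal pinching constant among all metrics lies between $1/2$ and Okayasu's constant $0.83$. We do not know whether it equals $1/2$, or whether the genus in Theorem \ref{genus} can be lowered to $1$, $2$ or $3$.
\end{remark}

\end{document}
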